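\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\mx}{\mathcal{X}}
\newcommand{\my}{\mathcal{Y}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\numberwithin{equation}{section}

\begin{document}
\title{The Efros--Shklovskii bound for the Coulomb gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Coulomb gap, Coulomb glass, density of states, rigidity}
\subjclass[2020]{82B44, 60K35}

\begin{abstract}
A system of localized electrons is said to have a `Coulomb gap' if the repulsion between the electrons forces the density of states to vanish at the Fermi level. Efros and Shklovskii argued in 1975 that in dimension $d=2$ or $3$, the number of levels per unit volume within distance $E$ of the Fermi level is at most of order $E^d$. The prediction is central to the theory of hopping conduction, but even the existence of the gap appears not to have been proved. This paper proves the Efros--Shklovskii bound, up to a power of $\log(1/E)$, for the ground state of the classical impurity band model of a 3D doped semiconductor. The same bound is proved for 2D and 3D lattice models with a random compensating charge. For the lattice model with a uniform compensating charge, the gap is shown to exist, with a weaker rate.
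\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Localized charges}
Let $\mx$ be a finite set of sites in the box $\Lambda=[0,L)^d$, and suppose that each site can hold at most one unit charge. If the charges ignore one another, the energy of a configuration $n\in\{0,1\}^{\mx}$ has the form $\sum_x v_xn_x$, where $v_x$ is the energy of the site $x$ measured from the Fermi level. When the $v_x$ are random, with a continuous density that is positive at zero, a fraction of order $E$ of the sites have $|v_x|\le E$.

With the Coulomb repulsion switched on, the energy becomes
\begin{equation}\label{ham}
H(n)=\sum_{x} v_xn_x+\frac12\sum_{x\ne x'}\frac{n_xn_{x'}}{|x-x'|}.
\end{equation}
Disordered systems of this kind are called Coulomb glasses. The kernel is $1/|x|$ for $d=2$ as well, since a 2D sample is a layer in physical space. A minimizer of $H$ is a \emph{ground state}. The role of $v_x$ is now played by the \emph{single-particle energy}
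\[
\ep_x=v_x+\sum_{x'\ne x}\frac{n_{x'}}{|x-x'|}.
\]
In a ground state, occupied sites have $\ep_x\le 0$, empty sites have $\ep_x\ge0$, and changing $n_x$ alone costs $|\ep_x|$. We call $x$ \emph{soft} if $|\ep_x|\le E$.

Fix a ground state, by any measurable rule if there are several, and let $N(E,Q)$ be the number of its soft sites in a set $Q$. The integrated density of states around the Fermi level is
\[
\mn(E):=\limsup_{L\to\infty}\frac{\ee(N(E,\Lambda))}{L^d}.
\]
There is a \emph{Coulomb gap} if $\mn(E)=o(E)$ as $E\to0$.

\subsection{The Coulomb gap}
A depletion of levels near the Fermi energy was proposed by Pollak~\cite{pollak} and Srinivasan~\cite{srinivasan}. Efros and Shklovskii~\cite{es} made it quantitative. Moving a charge from an occupied site $x$ to an empty site $x'$ cannot lower the energy of a ground state, so
\begin{equation}\label{hop}
\ep_{x'}-\ep_x\ge |x-x'|^{-1}.
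\end{equation}
This suggests that soft sites are at distances of order at least $1/E$ from each other, and hence that
\begin{equation}\label{esbound}
\mn(E)\le CE^d.
\end{equation}
This is the integrated form of the bound $C|E|^{d-1}$ for the density of states. It is the origin of the $\exp(-cT^{-1/2})$ law for hopping conductivity at low temperature $T$.

The argument is not a proof, because \eqref{hop} says nothing about two sites on the same side of the Fermi level. It allows large regions in which occupied soft sites are plentiful and empty ones are absent. Clustering of soft sites of one type is in fact seen in simulations~\cite{dlr}.

The physics literature on the gap is extensive. It includes tunneling experiments~\cite{masseylee}, simulations~\cite{begs, evs, dlr, mrd} and mean-field theories~\cite{mullerioffe, mullerpankov}; see the monograph~\cite{se} and the recent review~\cite{shklovskii}. There is no consensus on whether \eqref{esbound} is saturated. Efros~\cite{efros} argued for a harder gap in 3D, and the exponents measured in~\cite{mrd} are larger than predicted. On the mathematical side, the thermodynamic limit of the energy has been established for disordered Coulomb systems~\cite{blanclewin}. For the density of states, we know of nothing beyond the bound $\mn(E)=O(E)$, which follows from Wegner's averaging argument~\cite{wegner} when the site energies are independent with bounded densities.

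Our starting point is a result on a different question. Chatterjee~\cite{chatterjee} proved that in the 3D hierarchical Coulomb gas at unit density, the charge of a dyadic cube of side $r$ fluctuates by only $O(r)$. His key step~\cite[Lemma 2.3]{chatterjee} fixes the cost of inserting one particle up to a bounded error, by testing the systems with and without that particle against each other. An excess of $k$ particles can therefore gain only $O(k)$, while its charging energy is of order $k^2/r$. Ganguly and Sarkar~\cite{gangulysarkar} treated the hierarchical gas in higher dimensions, and Cohen and Hern\'andez~\cite{cohenhernandez} used related one-particle estimates for the Euclidean gas.

We read this rigidity as a statement about response. Raising the potential in a region of size $r$ by one unit should expel only $O(r)$ charges. If the region contains a soft site, then a further change of order $E$ in the potential moves one charge. So soft sites should be present for only a fraction $O(Er)$ of the values of the potential. In a doped semiconductor the disorder itself varies this potential, and the argument can be made rigorous.

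\subsection{The impurity band model}
Let $d=3$, $K\in(0,1)$ and $\mu\in\rr$. Let $\mx$ and $\my$ be independent Poisson processes in $\Lambda$ with intensities $1$ and $K$. Their points are the \emph{donors} and the \emph{acceptors}. Each acceptor carries the charge $-1$. The donor $x$ carries the charge $n_x$, which is $1$ if it has lost its electron and $0$ otherwise. The energy is \eqref{ham} with
\[
v_x=\mu-\sum_{y\in\my}\frac1{|x-y|}.
\]
Thus $-\ep_x$ is the energy of an electron at $x$, measured from the chemical potential~$\mu$. This is the classical impurity band model of a lightly doped semiconductor with compensation $K$; see~\cite{evs, se}. The positions of the impurities are the only source of randomness, and the Coulomb kernel is not cut off at short or long distances.

\subsection{Results for the impurity band}
The main theorem gives \eqref{esbound} up to a logarithmic factor, in a local form that is uniform in the size of the sample.

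\begin{thm}[Coulomb gap in the impurity band]\label{mainthm}
There is a constant $C$, depending only on $K$ and $\mu$, such that the following holds. Let $0<E\le 1/3$, and let $Q\subseteq\Lambda$ be a cube of side $1/E$ at distance at least $1/E$ from the boundary of $\Lambda$. Then
\[
\ee(N(E,Q))\le C(\log(1/E))^C.
\]
Consequently, $\mn(E)\le CE^3(\log(1/E))^C$.
\end{thm}

The response argument for a single region does not exclude clustering, and by itself it gives a much weaker bound. We therefore vary the potentials of four regions independently. This shows that four separated cubes of side $r$ all contain soft sites with probability at most $(Er)^4$, up to logarithms (Theorem~\ref{fourthm}). An iteration over scales turns this into the exponent $3$.

Several other ingredients have precedents. Shifting the disorder by an amount that barely changes its law is familiar from Aizenman and Wehr~\cite{aw}. Theorem~\ref{fourthm} is a coarse-grained relative of the estimates of Wegner~\cite{wegner} and Minami~\cite{minami}. Lemma~\ref{countlmm} is in the spirit of Alexandrov's method of measuring the image of a gradient map. Lemma~\ref{potlmm} is a rigorous form of the nonlinear screening described in~\cite{se}; for maximum principles in Coulomb gases, see~\cite{thoma}.

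\subsection{Results for lattice models}\label{latticeresults}
Now let $d=2$ or $3$, let $L$ be an integer, and let $\mx=\Lambda\cap\zz^d$. Consider the energy
\begin{equation}\label{latham}
H(n)=\sum_x\phi_xn_x+\frac12\sum_{x\ne y}\frac{(n_x-q_x)(n_y-q_y)}{|x-y|},
\end{equation}
which has the form \eqref{ham} up to an additive constant. The $\phi_x$ are i.i.d.~real random variables, and they include the chemical potential. The compensating charges $q_x$ are i.i.d., independent of $\phi$, with values in $[0,1]$ and mean $K\in(0,1)$. An arbitrarily small amount of randomness in these charges is enough for the predicted exponent.

\begin{thm}[Random compensating charge in 2D and 3D]\label{randomthm}
Suppose that on some open interval the law of $q_x$ has a positive $C^2$ density. Let the law of $\phi_x$ be arbitrary. Then for $0<E\le1/3$,
\[
\mn(E)\le CE^d(\log(1/E))^C,
\]
where $C$ depends only on the two laws.
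\end{thm}

The case $q_x\equiv K$ is the model of Efros~\cite{efros}. Here the disorder can shift the potential of a large region only slightly. We prove that the gap exists, but we do not reach the exponent in \eqref{esbound}.

\begin{thm}[Uniform compensating charge in 2D and 3D]\label{uniformthm}
Suppose that $q_x\equiv K$ and that $\phi_x$ is Gaussian with positive variance. Then for $0<E\le1/3$,
\[
\mn(E)\le
\begin{cases}
CE^{6/5}(\log(1/E))^C&\text{if } d=3,\\
CE(\log(1/E))^{-1/2}&\text{if } d=2,
\end{cases}
\]
where $C$ depends only on $K$ and the law of $\phi_x$.
\end{thm}

All three theorems are upper bounds at zero temperature. No lower bound on $\mn(E)$ is claimed.

\section{Proofs for the impurity band}

\subsection{Notation}\label{notation}
The letters $C$ and $c$ denote positive constants that depend only on the parameters of the model and may change between occurrences. They never depend on $L$, $E$ or $r$. We assume that $L\ge1$. Lemmas~\ref{countlmm}--\ref{potlmm} will be reused in Section~\ref{latticesec}, so they allow $d=2$, with $\rr^2$ regarded as a plane in $\rr^3$. Balls $B(z,u)$ are always balls of $\rr^3$.

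Let $K'=\min\{K,1-K\}$, and fix $b\in(0,1/2)$ with $\frac{4\pi}{3}(6b)^3\le K'/2$. Fix a smooth radial probability density $\eta$ supported in $B(0,b)$, and put $J=\eta*|\cdot|^{-1}$. Then $J$ is smooth, $-\Delta J=4\pi\eta$, and
\[
J(x)=|x|^{-1}\ \text{ for } |x|\ge b,\qquad |\nabla^jJ(x)|\le C(1+|x|)^{-1-j}\ \text{ for } j\le2.
\]
Let $q=\sum_{y\in\my}\delta_y$. The net charge and the potential of a configuration $n$ are
\[
\rho=\sum_xn_x\delta_x-q,\qquad V=J*\rho.
\]

A donor is \emph{ordinary} if there is no other impurity within distance $b$ of it. Let $\mx^\circ$ be the set of ordinary donors. For $x\in\mx^\circ$ we have $|\ep_x-V(x)|\le\Theta:=|\mu|+J(0)$. Hence every ground state satisfies
\begin{equation}\label{stable}
V(x)>\Theta\implies n_x=0,\qquad V(x)<-\Theta\implies n_x=1\qquad(x\in\mx^\circ).
\end{equation}

An acceptor is \emph{free} if its distance from $\mx$ exceeds $b$. Adding $\frac12\sum_{y,y'}J(y-y')$ to $H$ changes neither the ground states nor the $\ep_x$, and we do so throughout this section. Then
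\begin{equation}\label{split}
H(n)=U(n)+\frac12\iint J(z-z')\,d\rho(z)\,d\rho(z'),
\end{equation}
where $U(n)$ does not depend on the free acceptors. We write $F=\min_nH(n)$.

\subsection{Preliminary calculations}
The first lemma is the response argument of the introduction, for four parameters. Let $e_1,\ldots,e_4$ be the standard basis of $\rr^4$.

\begin{lmm}\label{countlmm}
Let $H(n;s)$ be $C^2$ functions of $s\in[-S,S]^4$, indexed by $n$ in a finite set, and let $A,\Gamma\ge0$. Let $\Sigma\subseteq[-S,S]^4$ be measurable. Suppose that for each $s\in\Sigma$ there are indices $n^0,\ldots,n^4$ and signs $\sigma_1,\ldots,\sigma_4$ such that:
\begin{enumerate}[\upshape(i)]
\item $H(n^a;s)\le\min_nH(n;s)+E$ for $0\le a\le4$;
\item the Hessian of each $H(n^a;\cdot)$ has norm at most $A$ on $[-S,S]^4$;
\item the vectors $p_a(s)=\nabla H(n^a;s)$ satisfy $|p_0|\le\Gamma$, and $|p_a-p_0-\sigma_ae_a|\le1/16$ for $1\le a\le4$.
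\end{enumerate}
Then $\leb(\Sigma)\le CE^4(1+\Gamma+AS)^4$.
\end{lmm}
\begin{proof}
Put $G(s)=\min_nH(n;s)-A|s|^2/2$ and $\tilde p_a(s)=p_a(s)-As$. Using $n^a$ as a competitor at $s'$, we get from (i) and (ii) that
\begin{equation}\label{super}
G(s')\le G(s)+E+\tilde p_a(s)\cdot(s'-s)\qquad(s,s'\in\Sigma,\ 0\le a\le4).
\end{equation}
Divide $\rr^4$ into cubes of diameter $1/16$. Sort the points of $\Sigma$ into classes according to their signs and the cube that contains $\tilde p_0(s)$. There are at most $C(1+\Gamma+AS)^4$ classes.

Let $s$ and $s'$ be in the same class, and let $\delta=s'-s$. Adding \eqref{super} for $(s,s',a)$ and for $(s',s,0)$ gives
\[
0\le2E+(\tilde p_a(s)-\tilde p_0(s'))\cdot\delta\le2E+\sigma_a\delta_a+|\delta|/8.
\]
The same holds with $s$ and $s'$ exchanged, so $|\delta_a|\le2E+|\delta|/8$ for $1\le a\le4$. Therefore $|\delta|\le4E+|\delta|/4$, and every class has diameter at most $6E$.
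\end{proof}

The second lemma is the iteration over scales. Cubes of side $r$ will be called \emph{$M$-separated} if their centers are pairwise at distance at least $Mr$.

\begin{lmm}\label{scalelmm}
Let $M$ be a positive integer, and let $1\le r_*<R$ be powers of two. Let $X$ be a random finite subset of a dyadic cube of side $R$ in $\rr^d$. Suppose that for every power of two $r\in[r_*,R]$ and any four $M$-separated dyadic subcubes of side $r$,
\[
\pp(X\text{ meets all four cubes})\le(r/R)^4.
\]
Then the expected number of dyadic subcubes of side $r_*$ that meet $X$ is at most $C(\log 2R)^C$, where $C$ depends only on $M$.
\end{lmm}
\begin{proof}
Let $Z_j$ be the expected number of dyadic subcubes of side $2^{-j}R$ that meet $X$. Take $j<j'\le9j/8$ with $2^{-j'}R\ge r_*$. In each cube of generation $j$, split the cubes of generation $j'$ into at most $M^d$ families, each of which is $M$-separated. If $Y$ members of a family meet $X$, then
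\[
Y\le3\cdot1_{\{Y>0\}}+Y(Y-1)(Y-2)(Y-3).
\]
Summing over all families and taking expectations, we get
\[
Z_{j'}\le3M^dZ_j+2^{dj}\,2^{4d(j'-j)}\,2^{-4j'}\le3M^dZ_j+1,
\]
because $4(d-1)j'\le3dj$ for $d\le3$. Also, $Z_j\le2^{24}$ for $j\le8$. Starting from $j=8$, the generation $\log_2(R/r_*)$ is reached in at most $C+C\log\log 2R$ such steps. The claim follows.
\end{proof}

\subsection{Estimates for the ground state energy}
We now show that inserting a charge costs a bounded amount of energy. The corresponding step in~\cite{chatterjee} uses the exchangeability of the particles, which is not available with frozen disorder. A maximum principle will take its place.

Let $\Lambda_b$ be the closed $b$-neighborhood of $\Lambda$ in $\rr^3$, and let $\tau$ be its hitting time for a Brownian motion $W$. Since $V$ is harmonic outside $\Lambda_b$ and vanishes at infinity,
\begin{equation}\label{harm}
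V(x)=\ee_x(V(W_\tau);\,\tau<\infty)\qquad(x\in\rr^3),
\end{equation}
where $\ee_x$ averages over the Brownian motion only.

\begin{lmm}\label{bmlmm}
There is a constant $\kappa\in(0,1/2]$ such that for all $z\in\Lambda_b$, $u\ge2$ and $x\in B(z,u)$,
\[
\ee_x(|W_\tau-z|^\kappa;\,\tau<\infty)\le Cu^\kappa.
\]
\end{lmm}
\begin{proof}
For $2\le u'\le L$, the ball $B(z,u')$ contains a $d$-dimensional subcube of $\Lambda$ of side $u'/4$. Squares and cubes have positive capacity in $\rr^3$. By scaling, a Brownian motion started in this ball hits $\Lambda$ before leaving $B(z,2u')$ with probability at least $c$. So $W$ leaves $B(z,2^mu)$ before time $\tau$ with probability at most $(1-c)^m$, as long as $2^{m-1}u\le L$. Moreover, $|W_\tau-z|\le3L$. It suffices to choose $\kappa$ with $2^\kappa(1-c)<1$.
\end{proof}

Given constants $C_0,c_0>0$, call a ball $B$ of radius $u$ \emph{balanced} if $|\mx\cap B|+q(B)\le C_0u^d$ and, in case $u\le L$,
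\[
q(B)-|(\mx\setminus\mx^\circ)\cap B|\ge c_0u^d,\qquad|\mx^\circ\cap B|-q(B)\ge c_0u^d.
\]
Thus emptying all the ordinary sites of such a ball makes its charge negative, and filling them makes it positive. For $z_*\in\Lambda$, let $T(z_*)$ be the infimum of all $T\ge1$ such that $B(z,u)$ is balanced whenever $z$ is within distance $1$ of $\Lambda$ and $u\ge T+\log(1+|z-z_*|)$.

\begin{lmm}\label{potlmm}
If $n$ satisfies \eqref{stable}, then $|V(z)|\le CT(z_*)^9$ for all $z_*\in\Lambda$ and all $z\in\Lambda_b$ with $|z-z_*|\le2$.
\end{lmm}
\begin{proof}
Let $z_0$ maximize $V(z)-|z-z_*|^\kappa$ over $\Lambda_b$. We will show that the maximum is at most $CT(z_*)^9$, and for this we may assume that $V(z_0)>0$. Put
\[
\ell_0=T(z_*)+1+\log(2+|z_0-z_*|),\qquad\ell=\lambda\ell_0^3,
\]
where $\lambda$ is a large constant. We claim that $V(z_0)\le C\ell^3$. If $\ell>L$, this holds because $B(z_0,3\ell)$ is balanced and contains all the charges. So let $\ell\le L$.

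The choice of $z_0$ gives $V(z)\le V(z_0)+|z-z_0|^\kappa$ on $\Lambda_b$. By \eqref{harm} and Lemma~\ref{bmlmm},
\begin{equation}\label{nearmax}
V\le V(z_0)+C\ell^\kappa\quad\text{on }B(z_0,4\ell).
\end{equation}
Write $V=V_1+V_2$, where $V_1$ is generated by the charges in $B(z_0,5\ell)$. Then $|V_1|\le C\ell^3$, and $V_2$ is harmonic in $B(z_0,4\ell)$. For a suitable $C$, the function $V(z_0)+C\ell^3-V_2$ is nonnegative in this ball and is $O(\ell^3)$ at its center. By Harnack's inequality,
\[
V\ge V(z_0)-C_1\ell^3\quad\text{on }B(z_0,2\ell).
\]

Suppose that $V(z_0)>C_1\ell^3+\Theta$. By \eqref{stable}, all ordinary sites in $B(z_0,2\ell)$ are empty. The number $(\rho*\eta)(B(z_0,u))$ is an average of $\rho(B(z,u))$ over $|z-z_0|\le b$, so it is at most $-c_0u^d$ for $\ell_0\le u\le\ell$. For $u\le\ell_0$, its absolute value is at most $C\ell_0^3\min\{u^3,1\}$. Let $m(u)$ be the mean of $V$ over $\partial B(z_0,u)$. Gauss's law gives
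\[
m(\ell)-V(z_0)=-\int_0^\ell\frac{(\rho*\eta)(B(z_0,u))}{u^2}\,du\ge c_0(\ell-\ell_0)-C\ell_0^3.
\]
This contradicts \eqref{nearmax} if $\lambda$ is large, and the claim is proved.

The maximum is therefore at most $C\ell_0^9-|z_0-z_*|^\kappa\le CT(z_*)^9$. The lower bound on $V$ is proved in the same way, with the ordinary sites filled instead of empty.
\end{proof}

By a \emph{displacement} we mean a move of each free acceptor by at most $1$, after which it is still free and in $\Lambda$. A displacement changes neither $\mx^\circ$ nor $U$.

\begin{lmm}\label{taillmm}
For suitable $C_0$ and $c_0$, there are random variables $T^*(z)$, $z\in\Lambda$, such that $\pp(T^*(z)>u)\le Ce^{-u}$ for all $u$, and $T(z)\le T^*(z)$ before and after any displacement.
\end{lmm}
\begin{proof}
Take a ball $B$ with integer center and integer radius $u$, and let $w=\leb(B\cap\Lambda)$. The numbers of donors, acceptors and non-ordinary donors in $B$ have means $w$, $Kw$ and at most $K'w/2$. Each is a sum, over $O(u^3)$ unit cubes, of variables dominated by Poisson variables of mean at most one. The cubes can be split into $27$ families within which these variables are independent. By Chernoff's bound, for any fixed $\delta>0$, all three numbers are within $\delta u^3$ of their means except with probability $Ce^{-cu^3}$.

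Any ball lies between two such balls whose radii differ by $O(1)$, with a margin of $1$ on each side to accommodate displacements. Also, $w\ge cu^3$ if the center is within bounded distance of $\Lambda$ and $C\le u\le L+C$. With $\delta$ small, the above estimates thus imply that the given ball is balanced, once its radius exceeds a constant. Let $T^*(z)$ be a large constant plus the smallest positive integer $T$ for which these estimates hold for all integer centers $z'$ and all integer radii $u\ge T+\log(1+|z'-z|)$. A union bound over $z'$ and $u$ gives the tail estimate.
\end{proof}

The next lemma records the insertion bound and sums it along a martingale.

\begin{lmm}\label{conclmm}
Let $\Omega\subseteq\Lambda$ be a union of $m$ disjoint unit cubes. Let $\mg$ be the $\sigma$-algebra generated by all the impurities other than the free acceptors in $\Omega$. Then $\|F-\ee(F|\mg)\|_{16}\le C\sqrt m$.
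\end{lmm}
\begin{proof}
Given $\mg$, the sets of free acceptors in the $m$ cubes are independent. Resample the set in one cube $D$, and mark the new quantities by primes. Let $\nu$ be the total number of old and new acceptors in $D$. Using the old ground state as a competitor in the new system, we get from \eqref{split} that
\[
F'-F\le-\int V\,d(q'-q)+C\nu^2.
\]
The same holds with the two systems exchanged. Hence
\[
|F'-F|\le\nu\sup_D(|V|+|V'|)+C\nu^2.
\]
The two systems have the same law, so Lemmas~\ref{potlmm} and~\ref{taillmm} give $\|F'-F\|_{16}\le C$.

Now reveal the cubes one by one. Each increment of the resulting Doob martingale is a conditional expectation of one of the variables $F-F'$. The lemma follows from Burkholder's inequality~\cite{burkholder}, in the form $\|\sum_id_i\|_p^2\le C_p\sum_i\|d_i\|_p^2$ for martingale differences $d_i$ and $p\ge2$.
\end{proof}

\subsection{Moving the acceptors}\label{movesec}
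From now on $E$ is smaller than a suitable constant, and
\begin{equation}\label{params}
t=(\log(1/E))^2,\qquad t^{10}\le r\le1/E.
\end{equation}
Let $Q_1,\ldots,Q_4$ be $10$-separated cubes of side $r$, whose centers $z_1,\ldots,z_4\in\Lambda$ are at distance at least $10r$ from $\partial\Lambda$. Call an event \emph{negligible} if its probability is at most $Cr^3e^{-ct}$. A union of boundedly many negligible events has probability at most $E^8$.

Fix a smooth $f:\rr^3\to[0,1]$ that equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. Put
\[
f_a(y)=f\Bigl(\frac{y-z_a}{r}\Bigr),\qquad\psi^0_a=-\frac{\nabla f_a}{4\pi K}.
\]
Moving a uniform density of acceptors along $\psi_a^0$ raises $v_x$ at the rate $f_a(x)$, since
\begin{equation}\label{meanresp}
-K\int\psi_a^0(y)\cdot\nabla_y\frac1{|x-y|}\,dy=-\frac1{4\pi}\int\frac{\Delta f_a(y)}{|x-y|}\,dy=f_a(x).
\end{equation}
To avoid the Coulomb singularity, we make the field flow around the donors while keeping its divergence small.

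Let $\chi$ be the convolution of $\eta$ with the indicator of the $2b$-neighborhood of $\mx$. It equals $1$ within distance $b$ of $\mx$, it vanishes outside the closed $3b$-neighborhood of $\mx$, and its derivatives are bounded by constants. Call the components of this last neighborhood \emph{clusters}. The expected number of self-avoiding chains of donors that start in a given unit cube and make $m$ steps of length at most $6b$ is at most $2^{-m}$, by the choice of $b$. So it is negligible that a cluster meeting one of the balls $B(z_a,3r)$ has diameter greater than $t$. If this happens, put $\psi_a=0$ for all $a$.

Otherwise, put $\psi_a=\psi_a^0$ outside the clusters. On a cluster whose lexicographically first donor is $x_0$, put
\begin{equation}\label{psidef}
\psi_a=\psi_a^0-\curl\Bigl(\tfrac12\chi(y)\,\psi_a^0(x_0)\times(y-x_0)\Bigr)-\chi\,(\psi_a^0-\psi_a^0(x_0)).
\end{equation}
Expanding the curl gives $\psi_a=(1-\chi)\psi^0_a-\frac12\nabla\chi\times(\psi_a^0(x_0)\times(y-x_0))$. Thus $\psi_a$ is smooth, vanishes within distance $b$ of $\mx$, and is supported in $B(z_a,3r)$. It depends only on the donors. Since $|\psi_a^0|\le C/r$ and $|\nabla\psi_a^0|\le C/r^2$, formula \eqref{psidef} gives
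\begin{equation}\label{psibd}
|\psi_a|+|\nabla\psi_a|\le Ct/r,\qquad|\dv\psi_a|\le Ct/r^2.
\end{equation}

Let $S=r^{1/4}/t$, which is at least $1$. For $s\in[-2S,2S]^4$, define
\[
\Phi_s(y)=y+\sum_{a=1}^4s_a\psi_a(y).
\]
By \eqref{psibd}, $\Phi_s$ is within $Cr^{-3/4}$ of the identity in $C^1$. It is therefore a diffeomorphism. It fixes all points outside $\Lambda$ and all points within distance $b$ of $\mx$, so $\my\mapsto\Phi_s\my$ is a displacement. Let $H(n;s)$ be the energy \eqref{split} with acceptors $\Phi_s\my$, and let
\[
F(s)=\min_nH(n;s),\qquad D=\max_{v\in\{-2S,2S\}^4}|F(v)-F(0)|.
\]

\begin{lmm}\label{costlmm}
There are random weights $\ml_s\ge0$ with $\|\sup_s\ml_s\|_2\le C$ such that
\begin{equation}\label{cov}
\ee(G(\mx,\my))=\ee(G(\mx,\Phi_s\my)\ml_s)
\end{equation}
for every measurable $G\ge0$. Moreover, $\|D\|_8\le Cr^{3/2}$.
\end{lmm}
\begin{proof}
Let $j_s=\det\nabla\Phi_s$ and $\ml_s=\prod_{y\in\my}j_s(y)$. Given $\mx$ and $|\my|$, identity \eqref{cov} is the change of variables formula. Expand the determinant as
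\[
j_s(y)-1=\sum_{1\le|\alpha|\le3}(s/S)^\alpha g_\alpha(y).
\]
By \eqref{psibd}, $|g_\alpha|\le CSt/r^2+C(St/r)^2\le Cr^{-3/2}$. Each $g_\alpha$ is supported in a set of volume $Cr^3$. It has integral zero, because $\int(j_s-1)=0$ for all $s$. For any fixed real $\lambda$, Campbell's formula gives
\[
\ee\Bigl(\exp\Bigl(\lambda\sum_{y\in\my}g_\alpha(y)\Bigr)\Bigm|\mx\Bigr)=\exp\Bigl(K\int(e^{\lambda g_\alpha}-1-\lambda g_\alpha)\Bigr)\le C(\lambda).
\]
Since $\log\ml_s\le8\sum_\alpha|\sum_yg_\alpha(y)|$, the bound on $\sup_s\ml_s$ follows.

Given $\mx$, the set $\Phi_v\my$ is a Poisson process of intensity $K(1+g)$, where $|g|\le Cr^{-3/2}$ and $g$ vanishes outside the balls $B(z_a,3r)$. Its density with respect to the law of $\my$ has second moment $\exp(K\int g^2)\le C$. Apply Lemma~\ref{conclmm} to a union of $Cr^3$ unit cubes covering these balls. The impurities that generate $\mg$ are not moved by $\Phi_v$, so the Cauchy--Schwarz inequality gives
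\[
\|F(v)-\ee(F|\mg)\|_8\le C\|F-\ee(F|\mg)\|_{16}\le Cr^{3/2}.
\]
This also holds for $v=0$, which proves the bound on $D$.
\end{proof}

Observe that the gradient $\nabla_s\ep_x$ does not depend on the configuration $n$.

\begin{lmm}\label{goodlmm}
Outside an event of probability at most $E^8$, the following hold for all $s\in[-2S,2S]^4$.
\begin{enumerate}[\upshape(a)]
\item For each $a$ and each donor $x\in Q_a$, $|\nabla_s\ep_x-e_a|\le1/16$.
\item If $n$ differs in at most one site from a ground state for some $s'\in[-2S,2S]^4$, then the Hessian of $H(n;\cdot)$ at $s$ has norm at most $A:=Ct^{12}r$.
\end{enumerate}
\end{lmm}
\begin{proof}
After discarding negligible events, we may assume that $\psi_a$ is given by \eqref{psidef}, that each unit lattice cube meeting $\bigcup_aB(z_a,4r)$ contains at most $t$ impurities, and that $T^*\le t$ at the corners of these cubes. Let $\my_0$ be the set of acceptors in $\bigcup_aB(z_a,3r)$. Then $|\my_0|\le Ctr^3$, and for all $z$ and $s$,
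\begin{equation}\label{hesssum}
\sum_{y\in\my_0}|\nabla^2J(z-\Phi_s(y))|\le Ct\log r\le Ct^2.
\end{equation}

(a) At $s=0$ we have $\partial\ep_x/\partial s_{a'}=\sum_{y\in\my}g(y)$, where
\[
g(y)=-\psi_{a'}(y)\cdot\nabla_y|x-y|^{-1}.
\]
Given $\mx$, this sum has mean $K\int g$. The first term of \eqref{psidef} contributes $f_{a'}(x)=\delta_{aa'}$ to the mean, by \eqref{meanresp}. The second term is divergence free and contributes nothing. The third is bounded by $Ct/r^2$ and contributes $O(t/r)$.

Since $\psi_{a'}$ vanishes near $x$, we have $|g(y)|\le C(t/r)(1+|x-y|)^{-2}$. Apply Campbell's formula to $\pm(r/t)g$. It shows that the sum differs from its mean by more than $1/200$ with conditional probability at most $Ce^{-cr/t}$. The union of these events over $x$ and $a'$ is negligible. Finally, by \eqref{psibd} and \eqref{hesssum}, the second derivatives of $\ep_x$ in $s$ are at most $Ct^4/r^2$. So $\nabla_s\ep_x$ varies by at most $CSt^4/r^2$ as $s$ varies. This proves (a) for small $E$.

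(b) Let $V'$ be the potential of the ground state at $s'$. By Lemmas~\ref{potlmm} and~\ref{taillmm}, $|V'|\le Ct^9$ on $B(z_a,3r+2)$. On the same ball, $\Delta V'$ has $C^1$ norm at most $Ct$. The interior estimate for Poisson's equation gives $|\nabla^2V'|\le Ct^9$ on $B(z_a,3r+1)$. The potential $V$ of $n$ at $s$ differs from $V'$ by the fields of at most one donor and of the acceptors in $\my_0$ at their two positions. By \eqref{hesssum}, $\nabla^2V$ obeys the same bound. Differentiating \eqref{split}, we get
\begin{align*}
\frac{\partial^2H(n;s)}{\partial s_a\partial s_{a'}}&=-\sum_{y\in\my_0}\psi_a(y)\cdot\nabla^2V(\Phi_s(y))\,\psi_{a'}(y)\\
&\qquad-\sum_{y,y'\in\my_0}\psi_a(y)\cdot\nabla^2J(\Phi_s(y)-\Phi_s(y'))\,\psi_{a'}(y').
\end{align*}
The right side has absolute value at most $C\,tr^3\,(t/r)^2(t^9+t^2)\le Ct^{12}r$.
\end{proof}

\subsection{Proofs of the upper bounds}
The preceding lemmas combine into the following estimate.

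\begin{thm}[Soft sites at all scales]\label{fourthm}
Let $E$, $t$, $r$ and $Q_1,\ldots,Q_4$ be as in Section~\ref{movesec}. The probability that some ground state has a soft site in each of the four cubes is at most $(Ct^{12}Er)^4$.
\end{thm}
\begin{proof}
Denote this probability by $P$. Let $\Sigma$ be the closed set of all $s\in[-S,S]^4$ for which the event occurs in the system with acceptors $\Phi_s\my$. Averaging \eqref{cov} over $s$ and applying the Cauchy--Schwarz inequality, we get
\begin{equation}\label{avg}
P\le\ee\Bigl(\sup_s\ml_s\cdot\frac{\leb(\Sigma)}{(2S)^4}\Bigr)\le C\Bigl\|\frac{\leb(\Sigma)}{(2S)^4}\Bigr\|_2.
\end{equation}

Assume that the conclusions of Lemma~\ref{goodlmm} hold. Take $s\in[-S,S]^4$ and any ground state $n^0$ at $s$, and let $p_0(s)=\nabla H(n^0;s)$. By part (b) of that lemma,
\begin{equation}\label{support}
F(v)\le F(s)+p_0(s)\cdot(v-s)+CAS^2\qquad(v\in[-2S,2S]^4).
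\end{equation}
Choose for $v$ the corner whose coordinates have signs opposite to those of $p_0(s)$. This gives
\[
S|p_0(s)|\le F(s)-F(0)+D+CAS^2.
\]
In particular $S|p_0(0)|\le D+CAS^2$. Then \eqref{support}, applied at the point $0$, shows that $F(s)-F(0)\le C(D+AS^2)$. Hence
\[
|p_0(s)|\le\Gamma:=C(D/S+AS).
\]

For $s\in\Sigma$, take a ground state $n^0$ with soft sites $x_a\in Q_a$, and obtain $n^a$ from $n^0$ by changing the occupation of $x_a$. As functions of the parameter, $H(n^a;\cdot)-H(n^0;\cdot)=\pm\ep_{x_a}$. So the hypotheses of Lemma~\ref{countlmm} hold, and
\[
\frac{\leb(\Sigma)}{(2S)^4}\le CE^4\Bigl(\frac1S+\frac D{S^2}+A\Bigr)^4.
\]
On the exceptional event of Lemma~\ref{goodlmm}, we bound this ratio by $1$, which contributes at most $CE^4$ to \eqref{avg}. By Lemma~\ref{costlmm}, $\|D\|_8/S^2\le Ct^2r$. Since $A=Ct^{12}r$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
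Since $\ee(N(E,Q))\le E^{-3}$, we may assume that $E$ is small. Let $r_*$ be the smallest power of two that is at least $t^{10}$. Let $R$ be the largest power of two with $Ct^{12}ER\le1$, where $C\ge1$ is the constant of Theorem~\ref{fourthm}. The cube $Q$ meets at most $Ct^{36}$ dyadic cubes of side $R$, and these are at distance at least $10R$ from $\partial\Lambda$. By Theorem~\ref{fourthm}, the soft sites in each of them satisfy the hypothesis of Lemma~\ref{scalelmm} with $M=10$. So the expected number of their dyadic subcubes of side $r_*$ that contain a soft site is at most $Ct^C$.

A subcube with at most $2r_*^3$ donors contributes at most $Ct^{30}$ soft sites. The subcubes with more donors contain, in expectation, at most $CE^{-3}e^{-cr_*^3}\le C$ donors in total. Thus $\ee(N(E,Q))\le Ct^C$.

For the bound on $\mn(E)$, tile $\Lambda$ by such cubes $Q$, leaving out a boundary layer of volume $O(L^2/E)$.
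\end{proof}

\section{Proofs for lattice models}\label{latticesec}
The scheme of the previous section applies to the models of Section~\ref{latticeresults} once we find a substitute for moving the acceptors. We may again assume that $E$ is small.

\subsection{Notation}
Let $q=\sum_xq_x\delta_x$, and define $J$, $\rho$ and $V$ as in Section~\ref{notation}. Then
\begin{equation}\label{latep}
\ep_x=\phi_x+V(x)-J(0)(n_x-q_x).
\end{equation}
Choose $\phi_*$ with $\pp(|\phi_x|>\phi_*)\le K'/2$, and call $x$ ordinary if $|\phi_x|\le\phi_*$. A displacement now means a change of each $\phi_x$ by at most $1$, and of each $q_x$ by at most $K'/8$ within $[0,1]$. The set of ordinary sites is kept fixed. With $\Theta=\phi_*+1+J(0)$, ground states satisfy \eqref{stable} before and after any displacement.

Lemma~\ref{taillmm} remains true. Indeed, for a ball of radius $u$, the total compensating charge and the number of non-ordinary sites are sums of independent bounded variables. By Hoeffding's inequality they are within $\delta u^d$ of their means except with probability $Ce^{-cu^d}$. Since $d\ge2$, this is enough for the union bound. Together with Lemma~\ref{potlmm} and \eqref{harm}, this shows in particular that the ground state potential satisfies
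\begin{equation}\label{vl2}
\sup_{z\in\rr^3}\|V(z)\|_2\le C.
\end{equation}
Let $t$ and $r$ be as in \eqref{params}.

\subsection{Random compensating charge}
\begin{proof}[Proof of Theorem \ref{randomthm}]
Let $\lambda$ be a large fixed integer. Take four $\lambda^2$-separated cubes $Q_a$ of side $r$ whose centers $z_a\in\Lambda$ are at distance at least $3\lambda r$ from the boundary of $\Lambda$ in $\rr^d$. Let $u_a$ be the multiple of the indicator of $\{y\in\mx:\lambda r\le|y-z_a|\le2\lambda r\}$ for which $\sum_yu_a(y)/|y-z_a|=1$. Then
\[
\|u_a\|_{\ell^\infty}\le Cr^{1-d},\qquad\|u_a\|_{\ell^1}\le Cr,\qquad\|u_a\|_{\ell^2}\le C.
\]
For $x\in Q_a$, the sum $\sum_yu_{a'}(y)/|x-y|$ is within $4/\lambda$ of $\delta_{aa'}$.

Let $I$ be the interval on which $q_x$ has the positive $C^2$ density $p$. Choose $\xi\in C_c^\infty(I)$ with $\ee(\xi(q_x))=1$. For $s\in[-1,1]^4$, replace $q_x$ by $q_x+\theta_x\xi(q_x)$, where $\theta_x=\sum_as_au_a(x)$. Since $r$ is large, this is a displacement, and at each site it is a diffeomorphism of $I$. The analog of \eqref{cov} holds with
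\[
\ml_s=\prod_{x:\,q_x\in I}\frac{(1+\theta_x\xi'(q_x))\,p(q_x+\theta_x\xi(q_x))}{p(q_x)}.
\]
Let $\zeta=(p\xi)'/p$ on $I$, and $\zeta=0$ elsewhere. The variables $\zeta(q_x)$ are bounded and have mean zero. By Taylor expansion,
\[
\log\ml_s\le C+\sum_a\Bigl|\sum_xu_a(x)\zeta(q_x)\Bigr|.
\]
So $\|\sup_s\ml_s\|_2\le C$ by Hoeffding's inequality, and \eqref{avg} holds with $S=1$.

Let $H(n;s)$ be the energy \eqref{latham} with the new charges. We check the hypotheses of Lemma~\ref{countlmm}, with $n^0,\ldots,n^4$ chosen as in the proof of Theorem~\ref{fourthm}. The function $H(n;\cdot)$ is quadratic, and its second derivatives are bounded by
\[
C\sum_{x\ne y}\frac{u_a(x)u_{a'}(y)}{|x-y|}\le Cr.
\]
Its first derivatives are $-\sum_xu_a(x)\xi(q_x)(\ep_x-\phi_x)$. Outside a negligible event, $T^*\le t$ on the supports of the $u_a$. By \eqref{latep} and Lemma~\ref{potlmm}, these derivatives are then at most $Ct^9r$ in absolute value, for every $s$ and every ground state at $s$. Lastly, for $x\in Q_a$,
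\[
\frac{\partial\ep_x}{\partial s_{a'}}=-\sum_y\frac{u_{a'}(y)\xi(q_y)}{|x-y|}.
\]
This is a sum of $O(r^d)$ independent terms of size $O(r^{-d})$, and its mean is within $4/\lambda$ of $-\delta_{aa'}$. If $\lambda$ is large, then outside a negligible event $|\nabla_s\ep_x+e_a|\le1/16$ for all such $x$.

Lemma~\ref{countlmm} and \eqref{avg} now show that all four cubes contain soft sites with probability at most $(Ct^9Er)^4$. Apply Lemma~\ref{scalelmm} with $M=\lambda^2$, with $r_*$ as before, and with $R$ the largest power of two such that $Ct^9ER\le1$. Each dyadic cube of side $R$ at distance at least $3\lambda R$ from the boundary contains at most $Ct^C$ soft sites in expectation. Hence $\mn(E)\le Ct^CR^{-d}$, which is the required bound.
\end{proof}

\subsection{Uniform compensating charge}
Here we can only shift the site energies. In 3D, the bound on the gradient in Lemma~\ref{countlmm} becomes the $O(r)$ rigidity of the charge itself.

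\begin{proof}[Proof of Theorem \ref{uniformthm} for $d=3$]
Let $Q_a$ and $f_a$ be as in Section~\ref{movesec}, and let $S=r^{-3/2}$. For $s\in[-S,S]^4$, put
\[
H(n;s)=H(n)+\sum_as_a\int f_a\,d\rho.
\]
Up to a term that does not involve $n$, this is the energy with $\phi$ replaced by $\phi+\sum_as_af_a$. The weights $\ml_s$ for this Gaussian shift satisfy
\[
\log\ml_s\le CS\sum_a\Bigl|\sum_xf_a(x)(\phi_x-\ee(\phi_x))\Bigr|.
\]
Since $S\|f_a\|_{\ell^2}\le C$, inequality \eqref{avg} holds.

The Hessians vanish, and $\nabla_s\ep_x=e_a$ for $x\in Q_a$. Since $\eta$ is radial, $|f_a-f_a*\eta|\le Cr^{-2}$. Therefore
\[
\int f_a\,d\rho=-\frac1{4\pi}\int V\Delta f_a+O(r).
\]
By Lemma~\ref{potlmm}, outside a negligible event this is $O(t^9r)$ for every $s$ and every ground state at $s$. Lemma~\ref{countlmm} and \eqref{avg} show that all four cubes contain soft sites with probability at most $(Ct^9Er^{5/2})^4$.

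Let $R$ be the largest power of two with $Ct^9ER^{5/2}\le1$. For $r\le R$, the probability is at most $(r/R)^4$. As in the previous proof, Lemma~\ref{scalelmm} gives $\mn(E)\le Ct^CR^{-3}\le Ct^CE^{6/5}$.
\end{proof}

In 2D a single scale gives no gain, and we will use a shift that acts on all scales at once. Two elementary estimates are needed.

\begin{lmm}\label{wegnerlmm}
Under the assumptions of Theorem~\ref{uniformthm}, for $x\ne y$ and $u,v>0$,
\[
\pp(|\ep_x|\le u,\,|\ep_y|\le v)\le Cuv.
\]
Moreover, if $u\ge2E$, then
\[
\frac{\pp(|\ep_x|\le E)}E\le\frac{2\,\pp(|\ep_x|\le u)}u+Cu.
\]
\end{lmm}
\begin{proof}
All the minimizers below are almost surely unique. Condition on the site energies other than $\phi_x$ and $\phi_y$. For each value of $(n_x,n_y)$, the optimal occupation of the other sites is then determined. So $(\ep_x-\phi_x,\ep_y-\phi_y)$ takes at most four values, and the first bound follows.

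Next, condition on the site energies other than $\phi_x$. There is a number $\theta$ such that $n_x=1$ for $\phi_x<\theta$ and $n_x=0$ for $\phi_x>\theta$. In the first case $|\ep_x|=\theta-\phi_x+\gamma$, where $\gamma\ge0$ does not depend on $\phi_x$. The event $\{n_x=1,|\ep_x|\le E\}$ is empty unless $\gamma\le E$, and it implies that $\phi_x\in[\theta-E,\theta]$. If $\gamma\le E$, then $\phi_x\in[\theta-u/2,\theta)$ implies that $n_x=1$ and $|\ep_x|\le u$. The Gaussian density is Lipschitz, so its averages over these two intervals differ by at most $Cu$. The case $n_x=0$ is symmetric, and adding the two cases gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniformthm} for $d=2$]
Let $R=(4E)^{-1/3}$ and $s=R^{-2}$, and assume that $L\ge R$. Fix $x_0\in\mx$ and put
\[
h=\eta*\Bigl(\frac1{|\cdot-x_0|}-\frac1R\Bigr)_+.
\]
On $\mx$ we have $0\le h\le C$, $\|h\|_{\ell^1}\le CR$ and $\|h\|_{\ell^2}^2\le C\log R$. Also, $h(x)\ge1/(2|x-x_0|)$ when $1\le|x-x_0|\le R/2$.

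Let $Y(\phi)$ be the value of $\int h\,d\rho$ in the ground state. It equals $V(x_0)$ minus the mean of $V$ over $\partial B(x_0,R)$, so $\|Y\|_2\le C$ by \eqref{vl2}. Define
\[
F(s')=\min_n\Bigl(H(n)+s'\int h\,d\rho\Bigr),\qquad G=2F(0)-F(s)-F(-s).
\]
Using the minimizers at $\pm s$ as competitors at $0$, we get $G\le s(Y(\phi-sh)-Y(\phi+sh))$. The density of the law of $\phi\pm sh$ with respect to that of $\phi$ has variance $\exp(Cs^2\|h\|_{\ell^2}^2)-1\le Cs^2\log R$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{gupper}
\ee(G)\le Cs^2\sqrt{\log R}.
\end{equation}

In the other direction, use the ground state at $0$ as a competitor at one of the points $\pm s$, and the same configuration changed at $x$ as a competitor at the other. This gives $G\ge sh(x)-|\ep_x|$. Also $G\ge0$, by concavity. With $w_x=(sh(x)-|\ep_x|)_+$, it follows that
\[
G\ge\max_xw_x\ge\sum_xw_x-Cs\sum_{x\ne y}1_{\{w_x>0,\,w_y>0\}}.
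\]
By Lemma~\ref{wegnerlmm}, the subtracted term has expectation at most $Cs^3R^2=Cs^2$. So \eqref{gupper} gives $\sum_x\ee(w_x)\le Cs^2\sqrt{\log R}$.

Let $g_x=\pp(|\ep_x|\le E)/E$ and $u_x=sh(x)/2$. If $1\le|x-x_0|\le R/2$, then $u_x\ge R^{-3}/2=2E$, and Lemma~\ref{wegnerlmm} gives
\[
\ee(w_x)\ge u_x\,\pp(|\ep_x|\le u_x)\ge\tfrac12u_x^2g_x-Cu_x^3.
\]
Since $\sum_xu_x^3\le Cs^3$, we conclude that
\[
\sum_{x:\,1\le|x-x_0|\le R/2}\frac{g_x}{|x-x_0|^2}\le C\sqrt{\log R}.
\]
Sum this over $x_0\in\mx$. Each $g_x$ receives a total weight of at least $c\log R$, so $\sum_xg_x\le CL^2(\log R)^{-1/2}$. Since $\ee(N(E,\Lambda))=E\sum_xg_x$, this is the required bound.
\end{proof}

\end{document}
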